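\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\renewcommand{\labelenumi}{{\rm(\roman{enumi})}}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\E}{\mathbb E}
\renewcommand{\P}{\mathbb P}
\newcommand{\Pb}{\mathbf P}
\newcommand{\Xc}{\mathcal X}
\newcommand{\Fi}{\mathcal F}
\newcommand{\Ti}{\mathcal T}
\newcommand{\eps}{\varepsilon}
\newcommand{\ov}{\overline}
\newcommand{\ti}{\tilde}

\title{The Brownian web of random interfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We construct an analogue of the Brownian web in which particles are replaced by interfaces. Each interface solves the additive stochastic heat equation on the circle, and two interfaces feel independent noise wherever they are apart. We prove that exactly one order preserving stochastic flow has these properties. It is the scaling limit of the graphical construction of two-dimensional Ising interfaces at zero temperature, jointly for any finite number of starting times and initial shapes. It is also the universal limit of stochastic heat equations whose noise decorrelates in the height variable. Its interfaces merge exactly in finite time, and from a unit stack of them an expected number of order $t^{-3/4}$ remains at a small time $t$. Ordered interfaces are handled by a comparison argument. The main work concerns interfaces that cross. We reduce their law to that of ordered ones by showing that the errors made at crossings annihilate each other.
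\end{abstract}

\tableofcontents

\section{Introduction and main results}

\subsection{Introduction}

The Brownian web \cite{Arr79,TW98,FINR04} consists of Brownian motions that start everywhere in space and time, move independently while apart, and never change order. It is the scaling limit of many one-dimensional systems \cite{SSS17}. Related objects have been built from stable processes \cite{MRV19}, from diffusions on the Sierpinski gasket \cite{BGS15}, and from general non-crossing real valued paths \cite{FS24}. With such limits in mind, Freeman and Swart \cite{FS23} introduced a Polish space of cadlag paths that have varying domains and take values in an arbitrary Polish space. This raises the question of which universal webs exist on larger state spaces. Euclidean space of dimension two or more is of no use here, since independent Brownian motions do not meet.

In this paper we obtain a universal web on an infinite-dimensional state space, by keeping the codimension equal to one. A domain wall of the zero temperature Ising model is a random walk in one dimension, and a fluctuating curve in two. Run all such curves with the same Poisson clocks, one for each spin. They then move independently where they are apart and stick where they touch. A single curve is known to rescale to the additive stochastic heat equation, also called the Edwards--Wilkinson equation \cite{DPS89}. We determine the joint limit and characterise it by a short list of axioms.

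Equivalently, we couple the height functions of the symmetric exclusion process through clocks that are independent for every site and every height. Dauvergne and Zhang \cite[end of Section~1.2]{DZ24} asked for the scaling limit of this coupling for asymmetric exclusion. Theorem~\ref{T:ising} answers the symmetric counterpart of their question, on the circle.

\subsection{Contact systems}

Let $\T:=\R/\Z$, and let $\Xc:=C(\T)$ carry the supremum norm and the pointwise order. We write $(f,\psi):=\int_\T f\psi\,dx$, and let $S_t$ and $p_t$ be the semigroup and the heat kernel of $\frac12\Delta$ on $\T$.

A \emph{noise} with \emph{covariance} $\gamma$ is a collection of continuous martingales $N^i(\psi)$, with $1\le i\le k$ and $\psi\in C^\infty(\T)$, that start in zero, are linear in $\psi$, and have brackets
\begin{equation}\label{noise}
[N^i(\psi),N^j(\chi)]_t=\int_0^t\!\!\int_\T\gamma_{ij}(s,x)\psi(x)\chi(x)\,dx\,ds,
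\end{equation}
where $\gamma$ is bounded and predictable. Statements about covariances are meant almost everywhere for $\P\otimes ds\otimes dx$. Given an adapted random signed measure $B$, we write $dy=\frac12\Delta y\,dt+dN+dB$ if $y$ is a continuous adapted $\Xc$-valued process with deterministic initial state, and
\[
(y_t,\psi)=(y_0,\psi)+\tfrac12\int_0^t(y_s,\psi'')\,ds+N_t(\psi)+\int_{[0,t]\times\T}\psi\,dB
\qquad(\psi\in C^\infty(\T)).
\]

A \emph{system of strings} is a process $h=(h^1,\dots,h^k)$ with $dh^i=\frac12\Delta h^i\,dt+dM^i$, where $M$ is a noise whose covariance $c$ satisfies $c_{ii}=1$. Each $M^i$ is then a space-time white noise, and each $h^i$ is a Gaussian random string in the sense of \cite{Fun83}. We call $h$ a \emph{contact system} if
\begin{equation}\label{contact}
c_{ij}(t,x)=0\quad\text{whenever }h^i_t(x)\ne h^j_t(x).
\end{equation}
We will see that this forces $c_{ij}=1_{\{h^i=h^j\}}$. Condition (\ref{contact}) does not determine the law: two independent strings with the same initial state satisfy it, and so do two identical strings. It does determine the law of strings that stay ordered.

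\begin{theorem}[Ordered strings]\label{T:ord}
For all $f^1\le\dots\le f^k$ in $\Xc$ there is a contact system started in $(f^1,\dots,f^k)$ such that $h^1_t\le\dots\le h^k_t$ for all $t\ge0$. Its law is unique.
\end{theorem}

\subsection{The Edwards--Wilkinson web}

Unlike the real line, $\Xc$ is not totally ordered, so Theorem~\ref{T:ord} says nothing about most pairs of initial states. As in \cite{LR04}, we describe a flow by its $k$-point motions. A \emph{monotone flow} is a family $\Pb$ of laws $\Pb_f$ of continuous $\Xc^k$-valued processes started in $f$, for all $k\ge1$ and $f\in\Xc^k$, such that:
\begin{enumerate}
\item For each $k$, the laws $\Pb_f$ form a time-homogeneous Markov family and depend weakly continuously on $f$.
\item Under $\Pb_f$, any selection $(h^{i_1},\dots,h^{i_l})$ has law $\Pb_{(f^{i_1},\dots,f^{i_l})}$.
\item If $f^i\le f^j$, then $\Pb_f$-almost surely $h^i_t\le h^j_t$ for all $t\ge0$.
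\end{enumerate}
It is a \emph{contact flow} if each $\Pb_f$ is the law of a contact system. The following is our main result.

\begin{theorem}[Characterisation]\label{T:main}
There exists exactly one contact flow.
\end{theorem}

Given finitely many starting points $z=(s,f)\in\R\times\Xc$, we run this flow from one starting time to the next and add strings as they are born. The resulting laws are consistent, so they define a family $(h^z)_{z\in\R\times\Xc}$. We call it the \emph{Edwards--Wilkinson web}. Each $h^{(s,f)}$ is a continuous path with domain $[s,\infty)$, which we regard as an element of the path space $\Pi(\Xc)$ of \cite{FS23}.

Strings that touch can peel apart again. Nevertheless, entire strings coalesce. Put $\ell(t):=t^{3/4}\wedge t^{1/2}$.

\begin{theorem}[Coalescence]\label{T:coal}
There are constants $0<c<C<\infty$ such that for all $f,g\in\Xc$ and $t>0$,
\begin{equation}\label{coal}
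\P\big[h^{(0,f)}_t\ne h^{(0,g)}_t\big]\le C\|f-g\|_1/\ell(t).
\end{equation}
The number $K_t$ of distinct strings among the $h^{(0,f+a)}_t$, with $a\in[0,1]$ dyadic, satisfies
\[
c/\ell(t)\le\E[K_t]-1\le C/\ell(t).
\]
\end{theorem}

\subsection{Invariance principles}

Let $n$ be even. A \emph{lattice interface} is a function $\eta\colon\Z/n\Z\to\Z$ with $|\eta(x+1)-\eta(x)|=1$ and $\eta(x)+x$ even. Attach an independent rate one Poisson clock to each $(x,y)$ with $x+y$ odd. When this clock rings, toss a fair coin $\omega\in\{-1,1\}$. Every interface with $\eta(x-1)=\eta(x+1)=y$ then sets $\eta(x):=y+\omega$, and all others stay as they are.

Place spins at the sites of the clocks, plus below the interface and minus above it, and declare diagonally adjacent sites to be neighbours. The rule above is then the usual graphical construction of the Ising heat bath dynamics at zero temperature. A coupling of this kind is used for mixing times in \cite{Lac16}.

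Let $\Xc_n\subset\Xc$ consist of the functions $x\mapsto n^{-1/2}\eta(nx)$, interpolated linearly in space. Every $f\in\Xc$ is a limit of functions $f_n\in\Xc_n$. For $z=(s,f)\in\R\times\Xc_n$, let $h^{n,z}_t(x):=n^{-1/2}\eta_{n^2t}(nx)$, $t\ge s$, be the rescaled evolution that starts in $f$ at time $s$. All these cadlag paths use the same clocks and coins.

\begin{theorem}[Ising interfaces]\label{T:ising}
Let $s_1,\dots,s_k\in\R$, and let $f^i_n\in\Xc_n$ converge to $f^i\in\Xc$. Then
\[
\big(h^{n,(s_i,f^i_n)}\big)_{1\le i\le k}\Longrightarrow\big(h^{(s_i,f^i)}\big)_{1\le i\le k}
\]
in $\Pi(\Xc)^k$ with the J1 topology.
\end{theorem}

The second class of models is continuous. Call $\rho\colon\R\to\R$ a \emph{correlation function} if it is smooth and positive definite with $\rho(0)=1$. Then $\rho(a-b)=\sum_m\sigma_m(a)\sigma_m(b)$ for a smooth map $\sigma\colon\R\to\ell^2$, each derivative of which has constant norm. Given independent space-time white noises $\xi_m$, the equation
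\begin{equation}\label{she}
\partial_tg=\tfrac12\Delta g+\sum_m\sigma_m(g)\,\xi_m
\end{equation}
has Lipschitz coefficients, and hence a unique solution from each starting point \cite{Wal86}. Solutions that start at time zero and use the same $\xi_m$ form a Markovian system of strings with $c_{ij}=\rho(g^i-g^j)$. We call it a \emph{$\rho$-system}.

\begin{theorem}[Height-dependent noise]\label{T:she}
Let $\rho_n$ be correlation functions that tend to zero locally uniformly on $\R\setminus\{0\}$. Then Theorem~\ref{T:ising} holds with $\Xc_n=\Xc$ and with $h^{n,z}$ the solutions of (\ref{she}) for $\rho_n$.
\end{theorem}

In particular, fix any $\rho$ that vanishes at infinity and consider (\ref{she}) on a circle of length $n$. Rescaling as above gives $\rho_n=\rho(\sqrt n\,\cdot\,)$, so the large scale limit does not depend on $\rho$.

\subsection{Discussion}

If the noise does not depend on the height, then the difference of two strings solves the deterministic heat equation. In the web, the difference instead solves
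\begin{equation}\label{diff}
\partial_tw=\tfrac12\Delta w+\sqrt2\,1_{\{w\ne0\}}\,\xi.
\end{equation}
This is the case $\alpha=0$ of the equation with noise coefficient $|w|^\alpha$. For $0<\alpha<3/4$, Mueller, Mytnik and Perkins \cite{MMP14} showed that uniqueness in law fails, because positive and negative mass can be created in equal amounts. In a monotone flow mass is never created, but it is annihilated where strings cross. One might fear that different microscopic models annihilate in different ways and so have different limits. Theorem~\ref{T:main} rules this out.

Several ingredients have a history. Lemma~\ref{L:comp} is a Slepian inequality \cite{Sle62}. Its proof follows the semigroup comparison method of \cite{CFG96}, which was carried over to stochastic heat equations in \cite{JKM17,CK20}. Two recent preprints \cite{Pre26a,Pre26b} prove uniqueness in law for nonnegative solutions of scalar equations with degenerate coefficients by comparison with a lattice equation, the second one using two barriers. Section~\ref{S:ord} is close to these in spirit, and we claim no novelty for the law of a single nonnegative solution of (\ref{diff}). The identification of an indicator coefficient through quadratic variation appears, for coloured noise, in \cite{Kon20}. The passage from covariances to joint laws in Subsection~\ref{S:char} is Newman's device \cite{New80}. Exchanging one flow for another on short time intervals is a form of Lindeberg's method, used for the directed landscape in \cite{DZ24}. To our knowledge, the web itself and the treatment of crossing strings in Section~\ref{S:cross} are new.

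Our convergence results concern finitely, and hence countably, many paths. We do not prove that the paths from all initial shapes in a bounded set form a compact set at positive times. We also do not treat the whole line or asymmetric dynamics.

\subsection{Outline of the proofs}

Section~\ref{S:prel} shows that subsequential limits of suitable models are contact flows, so that everything depends on uniqueness. Section~\ref{S:ord} treats ordered strings. They are less correlated than a $\rho$-system with short range $\rho$, but become more correlated than such a system when they are shifted slightly apart. These two bounds determine their law.

Crossing strings cannot be shifted apart. In Section~\ref{S:cross} we couple two contact flows on short time intervals through ordered strings. The error in each step has mean zero and is bounded by the mass annihilated in that step. This only bounds the total error by a constant. The key result, Proposition~\ref{P:nocreate}, shows that errors of this kind cancel completely in the limit. Section~\ref{S:main} completes the proofs.

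\section{Noises and flows}\label{S:prel}

A noise extends to a collection of orthogonal martingale measures \cite{Wal86}. If $dy=\frac12\Delta y\,dt+dN+dB$, then for $s<T$,
\begin{equation}\label{mild}
d\big(S_{T-s}y_s(x)\big)=\int_\T p_{T-s}(x-z)\,(N+B)(ds,dz),
\end{equation}
and $S_{T-s}y_s(x)\to y_T(x)$ as $s\uparrow T$. The function $p_{2t}(0)=\|p_t\|_2^2$ is decreasing and comparable to $1+t^{-1/2}$. Its integral
\begin{equation}\label{V}
V(t):=\int_0^tp_{2s}(0)\,ds
\end{equation}
is comparable to, and at most, $t+\sqrt t$.

\subsection{The zero set}

\begin{lemma}[No noise on the zero set]\label{L:zero}
If $dw=\frac12\Delta w\,dt+dN$, where $N$ has covariance $\gamma$, then $\gamma=0$ on $Z:=\{w=0\}$.
\end{lemma}

\begin{proof}
Write $\nabla_rf:=f(\cdot+r)-f$ and $D_r:=r^{-1}(\nabla_rw)^2$. Fix $0<t_0<T$. By Fourier expansion, the kernel $k_r(t,x):=r^{-1}(\nabla_rp_t(x))^2$ has total mass $1-r$, and it concentrates at the origin as $r\downarrow0$. By (\ref{mild}) and Burkholder's inequality, $D_r$ is therefore bounded in $L^2(\Omega\times[t_0,T]\times\T)$.

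If $t_0\le s<t$ and $Y$ is bounded and $\Fi_s$-measurable, then
\[
\E[YD_r(t,x)]=\E\big[Yr^{-1}(\nabla_rS_{t-s}w_s(x))^2\big]+\E\Big[Y\int_s^t\!\!\int_\T k_r(t-u,x-z)\gamma(u,z)\,dz\,du\Big].
\]
The first term is bounded and tends to zero. The second tends to $\E[Y\gamma(t,x)]$ in $L^1(dt\,dx)$. By density of simple processes, $\E\iint HD_r\to\E\iint H\gamma$ for every predictable $H\in L^2$.

Take $H=1_Z$. The function $1_ZD_r$ vanishes outside the set $\{w_t(x)=0,\ w_t(x+r)\ne0\}$, whose measure tends to zero because translation is continuous in $L^1$. By Cauchy--Schwarz, $\E\iint1_Z\gamma=0$.
\end{proof}

Applied to $w=h^i-h^j$, which has $\gamma=2-2c_{ij}$, the lemma shows that contact systems satisfy
\begin{equation}\label{ind}
c_{ij}=1_{\{h^i=h^j\}}.
\end{equation}
In particular, a contact system is also one in its own filtration.

\subsection{Weak limits}

We will use the following standard fact.

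\begin{lemma}[Limits of noises]\label{L:lim}
Let $N^{n,i}(\psi)$ be cadlag martingales that start in zero and are linear in $\psi$. Assume that for each $\psi$ their jumps are bounded by constants that tend to zero. Assume that their predictable brackets satisfy (\ref{noise}), up to uniformly vanishing errors on bounded time intervals, with uniformly bounded covariances $\gamma^n$. Then $(N^n,\gamma^n)$ is tight, where we use a countable dense set of test functions and the weak-$*$ topology of $L^\infty$. Each limit point is a noise together with its covariance. This remains true if the filtration also contains the joint limits of further adapted processes and measures.
\end{lemma}

\begin{proof}
The brackets are asymptotically uniformly Lipschitz, which gives tightness and continuity of the limits \cite[VI.4.13 and VI.3.26]{JS03}. Fourth moments are bounded by Burkholder's inequality. Hence the martingale identities, tested against bounded continuous functions of the past, pass to the limit.
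\end{proof}

\begin{prop}[Limits of flows]\label{P:lim}
Let $\Xc_n\subset\Xc$ be closed under $\wedge$ and $\vee$, and assume that each $f\in\Xc$ is a limit of functions $f_n\in\Xc_n$. Let $\Pb^n_f$, $f\in\Xc_n^k$, be time-homogeneous Markov families of cadlag processes that satisfy (ii) and (iii), and under which $(h^i_t,1)$ has constant mean. Assume that whenever $f_n\to f$, the laws $\Pb^n_{f_n}$ are tight and their limit points are laws of contact systems. Then each subsequence has a further subsequence along which, for some contact flow $\Pb$,
\begin{equation}\label{contconv}
\Pb^n_{f_n}\Longrightarrow\Pb_f\quad\text{whenever }f_n\to f.
\end{equation}
\end{prop}

\begin{proof}
The strings started in $f^1$ and $f^2$ lie between those started in $f^1\wedge f^2$ and $f^1\vee f^2$. Since means are conserved,
\begin{equation}\label{L1}
\E\|h^1_t-h^2_t\|_1\le\|f^1-f^2\|_1.
\end{equation}
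Fix an approximating sequence for each element of a countable dense subset of $\Xc$. By a diagonal argument, the laws started from all finite tuples of these converge along a subsequence. By (\ref{L1}), for arbitrary $f_n\to f$ all limit points of $\Pb^n_{f_n}$ along this subsequence have the same finite-dimensional distributions, and these depend only on $f$. This defines $\Pb_f$ and proves (\ref{contconv}).

Convergence of the form (\ref{contconv}) implies that $\Pb_f$ is continuous in $f$. It also allows us to pass to the limit in the Markov property, by the extended continuous mapping theorem. Properties (ii) and (iii) are preserved by weak limits.
\end{proof}

\section{Ordered strings}\label{S:ord}

\subsection{A comparison lemma}

Let $\Ti$ be the class of functions $F(f)=\Phi\big((f^i,\psi_l)_{i\le k,\,l\le m}\big)$, where $\psi_l\in C^\infty(\T)$, and $\Phi$ is smooth with bounded derivatives of every order two and higher. Set
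\[
F_{ij}(f;x,y):=\sum_{l,l'}\partial_{il}\partial_{jl'}\Phi\cdot\psi_l(x)\psi_{l'}(y).
\]
Let $\Ti_+$ consist of those $F\in\Ti$ with $F_{ij}\ge0$ for all $i\ne j$.

\begin{lemma}[Comparison]\label{L:comp}
Let $g$ be a $\rho$-system and let $h$ be any system of strings, both started in $f$.
\begin{itemize}
\item[\rm(a)] If $c_{ij}\le\rho(h^i-h^j)$ for all $i\ne j$, then $\E F(h_t)\le\E F(g_t)$ for all $F\in\Ti_+$. The same holds with both inequalities reversed.
\item[\rm(b)] If $f^i\le f^j$, then $g^i_t\le g^j_t$ for all $t$. In particular, $\rho$-systems satisfy (\ref{L1}).
\end{itemize}
\end{lemma}

\begin{proof}
Divide $\T$ into cells $I_x:=[x/n,(x+1)/n)$ and identify vectors with step functions. Let $\Delta_n$ be $n^2$ times the discrete Laplacian, let $q_t$ be the transition kernel of $\frac12\Delta_n$, and let $f^n$ be the cell average of $f$. Define $h^n$ by
\[
dh^{n,i}_t(x)=\tfrac12\Delta_nh^{n,i}_t(x)\,dt+n\,dM^i_t(1_{I_x}),\qquad h^n_0=f^n.
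\]
Different cells have orthogonal noise. Within a cell the brackets have rate $nc^n_{ij}$, where $c^n$ is the cell average of $c$. In particular $c^n_{ii}=1$, and $c^n\to c$ boundedly almost everywhere. The kernels $nq_s$ converge to $p_s$ in $L^2([0,t]\times\T^2)$, as one sees from their Fourier series (compare \cite{Gyo98}). Hence $h^n_s\to h_s$ in $L^2(\Omega\times\T)$ for each $s$.

Next, let $W_{m,x}$ be independent Brownian motions and consider the finite-dimensional diffusion
\[
dG^i_s(x)=\tfrac12\Delta_nG^i_s(x)\,ds+\sqrt n\sum_m\sigma_m\big(G^i_s(x)\big)\,dW_{m,x}(s).
\]
Its coefficients are smooth with bounded derivatives. For $F\in\Ti$, the function $u_n(s,G_0):=\E F(G_s)$ is therefore a classical solution of the backward equation, with derivatives of polynomial growth. Apply It\^o's formula to $u_n(t-s,h^n_s)$. The drift terms and the second order terms with $i=j$ cancel, leaving
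\begin{equation}\label{ito}
\E F(h^n_t)-u_n(t,f^n)=\sum_{i<j}\E\int_0^t\!\!\int_\T\big(c^n_{ij}-\rho(h^{n,i}-h^{n,j})\big)K^n_{ij}\,dx\,ds,
\end{equation}
where $K^n_{ij}:=n^2\partial_{i,x}\partial_{j,x}u_n(t-s,h^n_s)$ on $I_x$.

We claim that $K^n_{ij}$ is bounded uniformly in $n$, and is nonnegative if $F\in\Ti_+$. Let $J^i_s(y):=\partial G^i_s(y)/\partial G^i_0(x)$. Since $G^i$ does not depend on $G^j_0$ for $j\ne i$,
\begin{equation}\label{hess}
\partial_{i,x}\partial_{j,x}u_n(s,G_0)=\E\sum_{y,z}J^i_s(y)J^j_s(z)\int_{I_y\times I_z}F_{ij}(G_s).
\end{equation}
Each $J=J^i$ solves $dJ(y)=\frac12\Delta_nJ(y)\,ds+J(y)\,dB_y$, where the $B_y$ are independent Brownian motions of rate $\kappa n$ and $\kappa:=-\rho''(0)$. By the Feynman--Kac formula, $J\ge0$. The function $R(s):=n\E\sum_yJ_s(y)^2$ satisfies
\[
R(s)=nq_{2s}(0)+\kappa\int_0^snq_{2(s-u)}(0)R(u)\,du,\qquad nq_{2s}(0)\le1+Cs^{-1/2}.
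\]
Iterating this equation bounds $\int_0^tR$ uniformly in $n$. Thus $\E(\sum_yJ_s(y))^2=1+\kappa\int_0^sR$ is uniformly bounded for $s\le t$, and the claim follows from (\ref{hess}).

It follows that
\[
\E F(h_t)-u_n(t,f^n)=\sum_{i<j}\E\int_0^t\!\!\int_\T\big(c_{ij}-\rho(h^i-h^j)\big)K^n_{ij}\,dx\,ds+o(1).
\]
Taking $h=g$ shows that $u_n(t,f^n)\to\E F(g_t)$ for all $F\in\Ti$. Part (a) is now immediate.

For (b), let $F(f)=\Phi((f^i-f^j,\psi))$ with $\psi\ge0$, where $\Phi$ vanishes on $(-\infty,0]$ and is positive elsewhere. Since $J\ge0$, the diffusion preserves order. So $u_n(t,f^n)=0$, and hence $\E F(g_t)=0$.
\end{proof}

\subsection{Uniqueness}

Fix a nonnegative correlation function that vanishes outside $(-1,1)$, for example the self-convolution of a suitable even bump function. Let $\rho^\eps$ be this function evaluated at $\cdot/\eps$. By (\ref{ind}) and Lemma~\ref{L:comp}, if $h$ is a contact system and $g^\eps$ is the $\rho^\eps$-system with the same initial state, then
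\begin{equation}\label{upper}
\E F(h_t)\le\E F(g^\eps_t)\qquad(F\in\Ti_+).
\end{equation}

\begin{prop}[Uniqueness for ordered strings]\label{P:ord}
Two ordered contact systems with the same initial state have the same law.
\end{prop}

\begin{proof}
Call them $h$ and $\hat h$, and call their initial state $f$. Let
\[
F(f)=\prod_{i,l}\Phi_{il}\big((f^i,\psi_l)\big),
\]
where $\psi_l\ge0$ and the $\Phi_{il}$ are distribution functions with smooth compactly supported densities. Such functions belong to $\Ti_+$, are Lipschitz for the $L^1$ norm, and determine laws on $\Xc^k$.

Put $e:=(\eps,2\eps,\dots,k\eps)$. The process $\hat h+e$ is a system of strings with nonnegative covariance. Its strings stay at least $\eps$ apart, so $\rho^\eps$ vanishes on their differences. Let $\ti g^\eps$ be the $\rho^\eps$-system started in $f+e$. By (\ref{upper}), (\ref{L1}), and the reversed form of Lemma~\ref{L:comp}(a),
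\[
\E F(h_t)\le\E F(g^\eps_t)\le\E F(\ti g^\eps_t)+C\eps\le\E F(\hat h_t+e)+C\eps,
\]
where $C$ depends only on $F$. Let $\eps\downarrow0$ and exchange the roles of $h$ and $\hat h$. This shows that $h_t$ and $\hat h_t$ have the same law.

Conditionally on its past, the future of an ordered contact system is almost surely again an ordered contact system. Uniqueness of one-time laws for all initial states therefore gives uniqueness in law, as in \cite[Theorem~4.4.2]{EK86}.
\end{proof}

\section{Crossing strings}\label{S:cross}

\subsection{Creation and annihilation}

In the next proposition, $y^1,y^2$ should be thought of as the positive and negative parts of a difference of two strings, and $y^3,y^4$ as those of an error. The first pair loses mass through annihilation. The second pair is allowed to gain mass, but no faster than the first pair loses it.

\begin{prop}[No creation at crossings]\label{P:nocreate}
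Let $\Lambda$ and $\Lambda-A$ be nonnegative adapted random measures on $[0,\infty)\times\T$, with finite expected total mass and without atoms in time. Let $y^1,\dots,y^4\ge0$ satisfy $y^1y^2=y^3y^4=0$ and
\begin{equation}\label{four}
\begin{aligned}
dy^b&=\tfrac12\Delta y^b\,dt+dN^b-d\Lambda&&(b=1,2),\\
dy^b&=\tfrac12\Delta y^b\,dt+dN^b+dA&&(b=3,4).
\end{aligned}
\end{equation}
Assume that the covariance $\gamma$ of the noise $N$ satisfies:
\begin{itemize}
\item[\rm(H1)] $\gamma_{bb}\le2$, with equality on $\{y^b>0\}$;
\item[\rm(H2)] $\gamma_{bc}\ge-\frac12\sqrt{\gamma_{bb}\gamma_{cc}}$ for all $b,c$;
\item[\rm(H3)] $\gamma_{bc}=\sqrt{\gamma_{bb}\gamma_{cc}}$ for $(b,c)=(1,2)$ and $(b,c)=(3,4)$.
\end{itemize}
Then $A\le0$ almost surely.
\end{prop}

We examine these fields at a small spatial scale $r\in\{2^{-j}:j\ge0\}$. The matching scales of time and height are $\tau:=r^2$ and $\theta:=\sqrt r$. In the \emph{window} with index $(t,x)\in[0,\infty)\times\T$, define the local masses
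\[
m^b_s:=\theta^{-1}S_{t+\tau-s}y^b_s(x)\qquad(t\le s\le t+\tau).
\]
For a measure $B$, let $B^{t,x}(ds):=\theta^{-1}\int_\T p_{t+\tau-s}(x-z)B(ds,dz)$ on the same time interval. By (\ref{mild}), $m^b$ is a continuous semimartingale. Its drift is $-\Lambda^{t,x}$ for $b=1,2$ and $A^{t,x}$ for $b=3,4$, and
\begin{equation}\label{brack}
d[m^b,m^c]_s=\theta^{-2}\int_\T p_{t+\tau-s}(x-z)^2\gamma_{bc}(s,z)\,dz\,ds.
\end{equation}
By (\ref{V}), $[m^b]\le2V(\tau)/\theta^2\le4$. At the end of the window, $m^1m^2=m^3m^4=0$.

If a bounded process $H^{t,x}_s$ is given in each window, then by Fubini's theorem,
\begin{equation}\label{fub}
\frac\theta\tau\int_0^\infty\!\!\int_\T\Big(\int H^{t,x}\,dB^{t,x}\Big)dx\,dt=\int\ov H\,dB,
\end{equation}
where
\[
\ov H(s,z):=\frac1\tau\int_{(s-\tau)^+}^s\int_\T p_{t+\tau-s}(x-z)H^{t,x}_s\,dx\,dt.
\]
For $s\ge\tau$ this is an average with respect to a probability measure. Formula (\ref{fub}) also shows that the drifts have integrable variation in almost every window, which is all we need.

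Our test functions are built from Brownian motion. Given the state at time $s$, let $X_1,\dots,X_4$ be independent Brownian motions absorbed at zero, where $X_b$ starts in $m^b_s$ and is evaluated at time $5-[m^b]_s\in[1,5]$. Writing $P,E$ for their law and expectation, set
\[
\phi_b:=P[X_b>0],\qquad U_{bc}:=E[X_b\wedge X_c]=\int_0^\infty P[X_b>a]P[X_c>a]\,da.
\]
These are smooth and solve the backward heat equation in each pair $([m^b],m^b)$. So It\^o's formula produces no terms in $d[m^b]$. Let $\partial_b$ denote the derivative in $m^b$ and put $\phi'_b:=\partial_b\phi_b$. Then $0<\phi_b'\le1$, the function $\phi_b$ is comparable to $1\wedge m^b$, and $\phi'_b$ is bounded below on $\{m^b\le1\}$.

By the reflection principle, $\partial_bP[X_b>a]$ is the density at $a$ of a reflected Brownian motion $X'_b$ with the same starting point and duration. Hence $\partial_b\partial_cU_{bc}\ge0$ and $\partial_bU_{bc}=P[X'_b<X_c]$. Put $D_{bc}:=(\partial_b+\partial_c)U_{bc}\in[0,2]$. For each $\beta>0$ there is a $c_\beta>0$ such that
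\begin{equation}\label{low}
D_{bc}\ge c_\beta\ \text{ if }m^b\vee m^c\ge\beta,\qquad
U_{bc}\ge c_\beta(m^b\wedge m^c)\ \text{ if }m^b\wedge m^c\ge\beta.
\end{equation}
For the first bound, assume $m^c\ge m^b$ and use the event $\{X'_b\le m^b+1,\ X_c>m^c+1\}$. For the second, use $\{X_b\ge m^b,\ X_c\ge m^c\}$.

Both $U_{12}$ and $U_{34}$ vanish at the end of the window, and by (H3) their second order terms are nonnegative. It\^o's formula therefore gives
\begin{equation}\label{U}
U_{12}(t)\le2\,\E\Big[\int d\Lambda^{t,x}\,\Big|\,\Fi_t\Big],\qquad
\E\Big[\int D_{34}\,dA^{t,x}\,\Big|\,\Fi_t\Big]\le0.
\end{equation}

\subsection{Small masses}

Here we show that annihilation takes place where both $m^1$ and $m^2$ are at least of order one. The reason is that the noise quickly makes a small mass either vanish or grow.

\begin{lemma}[Small masses do not persist]\label{L:small}
There are constants $\alpha(\beta)$, tending to zero as $\beta\downarrow0$, such that for $b=1,2$ and all $r,t,x$,
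\[
\frac1\tau\int_\tau^{2\tau}\E\big[\beta\theta\wedge S_\tau y^b_{t+u}(x)\,\big|\,\Fi_t\big]\,du\le\alpha(\beta)\,S_{4\tau}y^b_t(x).
\]
\end{lemma}

\begin{proof}
We argue conditionally on $\Fi_t$, shift time so that $t=0$, and write $y=y^b$. The process $n_u:=\theta^{-1}S_{4\tau-u}y_u(x)$ is a nonnegative supermartingale. We must bound the time average of $\E[\beta\wedge\theta^{-1}S_\tau y_u(x)]$ by $\alpha(\beta)n_0$. We may assume $n_0\le\sqrt\beta\le1$, since otherwise $\beta\le\sqrt\beta\,n_0$. By Markov's inequality, the event $\{n_u\ge\sqrt\beta\}$ contributes at most $\sqrt\beta\,n_0$.

Let $D>0$ and let $I$ be the set of points within distance $Dr$ of $x$. Outside $I$ we have $p_\tau(x-\cdot)\le\sqrt2e^{-D^2/4}p_{2\tau}(x-\cdot)$. Moreover $\E y_u\le S_uy_0$, and $p_s\le\sqrt{s'/s}\,p_{s'}$ for $s\le s'$. So the part of $y_u$ outside $I$ contributes at most $2e^{-D^2/4}n_0$.

On $I$, we use that for any $L>0$,
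\begin{equation}\label{split}
y_u\le L\theta\,1_{\{y_u>0\}}+y_u^2/(L\theta).
\end{equation}
For $z\in I$ and $u\in[\tau,2\tau]$, comparison of heat kernels gives $a:=S_uy_0(z)\le C_D\theta n_0$. By (\ref{mild}), $y_u(z)$ is at most the final value of a nonnegative continuous martingale that starts in $a$ and has bracket at most $C\theta^2$. This martingale is a time-changed Brownian motion, so its bracket is also at most the time $T_0$ at which that Brownian motion hits zero. Hence
\[
\E y_u(z)^2\le a^2+\E[T_0\wedge C\theta^2]\le a^2+C'a\theta\le C_D\theta^2n_0.
\]
The second term in (\ref{split}) thus contributes at most $C_Dn_0/L$.

Finally, on $I$ we have $p_\tau(x-\cdot)\le C/r$ and $p_{4\tau-u}(x-\cdot)\ge c_D/r$. By (H1), the first term in (\ref{split}) contributes, on the event $\{n_u<\sqrt\beta\}$, at most
\[
C_DL\,\E\int_0^{2\tau}1_{\{n_u<\sqrt\beta\}}\,d[n]_u\le2C_DL\sqrt\beta\,n_0.
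\]
The last inequality is It\^o's formula for the increasing concave function $n\mapsto\int_0^n(\sqrt\beta-a)^+da$. With $L=\beta^{-1/4}$, the total is at most $(\sqrt\beta+2e^{-D^2/4}+C_D\beta^{1/4})n_0$. Take the infimum over $D$.
\end{proof}

\begin{lemma}[Annihilation needs mass]\label{L:mass}
For each $T<\infty$,
\[
\lim_{\beta\downarrow0}\ \limsup_{r\downarrow0}\ \E\int_{[0,T]\times\T}\ov{1_{\{m^1\wedge m^2<\beta\}}}\,d\Lambda=0.
\]
\end{lemma}

\begin{proof}
For $\beta\in(0,\infty]$, define the finite quantities
\[
R_\beta(r):=\frac1\tau\,\E\int_0^T\!\!\int_\T S_\tau y^1_t\wedge S_\tau y^2_t\wedge\beta\theta\;dx\,dt.
\]
By Tanaka's formula, the drift of $m^1\wedge m^2\wedge\beta$ is at most $-1_{\{m^1\wedge m^2<\beta\}}\,d\Lambda^{t,x}$. By (\ref{fub}), the expectation in the lemma is therefore at most $R_\beta(r)$.

Apply Lemma~\ref{L:small} with the index $b$ for which $S_{4\tau}y^b_t(x)$ is smaller, and integrate over $t\le T$ and $x$. Bounding the contribution of the times in $[0,2\tau]$ trivially, we get
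\begin{equation}\label{rec}
R_\beta(r)\le2\beta\theta+4\alpha(\beta)R_\infty(2r).
\end{equation}
On the other hand, (\ref{low}) and the first inequality in (\ref{U}) give
\[
R_\infty(r)\le R_\beta(r)+2c_\beta^{-1}\E\Lambda([0,\infty)\times\T).
\]
Choose one $\beta$ with $4\alpha(\beta)\le\frac12$. The two bounds yield $R_\infty(r)\le\frac12R_\infty(2r)+C$, so $R_\infty$ is bounded. Inserting this in (\ref{rec}) for general $\beta$ proves the lemma.
\end{proof}

\subsection{Absence of creation}

\begin{proof}[Proof of Proposition~\ref{P:nocreate}]
Assume that the claim is false. The measures $\Lambda$ and $A$ are adapted and continuous in time, so they have predictable densities with respect to $\mu:=\Lambda+(\Lambda-A)$. Hence there are a $\kappa>0$ and a predictable set $\Gamma\subset\Omega\times[0,\infty)\times\T$ such that $A\ge\kappa\Lambda$ on $\Gamma$, and such that the finite measure
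\[
\pi(d\omega,ds,dz):=1_\Gamma\,\P(d\omega)\Lambda(ds,dz)
\]
has total mass $|\pi|>0$.

\medskip\noindent\emph{Step 1: localisation.} Let $H,H'\ge0$ be bounded uniformly in $r,t,x$. We claim that if
\begin{equation}\label{loc1}
\E\Big[\int H\,dA^{t,x}-\int H'\,d\Lambda^{t,x}\,\Big|\,\Fi_t\Big]\le0
\end{equation}
in almost every window, then
\begin{equation}\label{loc2}
\kappa\limsup_{r\downarrow0}\int\ov H\,d\pi\le\limsup_{r\downarrow0}\int\ov{H'}\,d\pi.
\end{equation}
Let $\chi(t,x)\in[0,1]$ be continuous and adapted. Multiply (\ref{loc1}) by $\chi(t,x)$ and use (\ref{fub}). By continuity, $\ov{\chi H}-\chi\ov H\to0$ pointwise and boundedly, and likewise for $H'$. Thus
\[
\limsup_{r\downarrow0}\E\int\chi\,\big(\ov H\,dA-\ov{H'}\,d\Lambda\big)\le0.
\]
Such functions $\chi$ approximate $1_\Gamma$ in $L^1(\P\otimes\mu)$. As $H$ and $H'$ are uniformly bounded, the same inequality holds for $\chi=1_\Gamma$. This gives (\ref{loc2}).

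\medskip\noindent\emph{Step 2: there is no error mass near points of creation.} By (\ref{U}), Step 1 applies to $H=D_{34}$ and $H'=0$. By (\ref{low}), $\phi_3\le\beta+D_{34}/c_\beta$ for every $\beta>0$. Therefore
\begin{equation}\label{step2}
\int\ov{\phi_3}\,d\pi\longrightarrow0.
\end{equation}

\medskip\noindent\emph{Step 3: a test function of three masses.} For $\eps>0$, put
\[
G:=\phi_1^4\phi_2^4\,\big(\eps+\phi_3+\phi_3^2/\eps\big).
\]
We claim that the second order term in It\^o's formula for $G$ is nonnegative. By (\ref{brack}), it suffices to check this with $\gamma_{bc}(s,z)$ in place of $d[m^b,m^c]$. Write $\xi_b:=\phi'_b\sqrt{\gamma_{bb}}$ and
\[
a_1:=\phi_1\phi_2^2\xi_1,\qquad a_2:=\phi_1^2\phi_2\xi_2,\qquad X:=a_1+a_2,\qquad Y:=\phi_1^2\phi_2^2\xi_3.
\]
By (H3), the second order term of $\phi_1^4\phi_2^4$ is $6a_1^2+16a_1a_2+6a_2^2\ge6X^2$. By (H2), its covariation with $\phi_3$ is at least $-2XY$. With $\zeta:=\phi_3/\eps$, the second order term of $G$ is therefore at least
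\[
6\eps(1+\zeta+\zeta^2)X^2-2(1+2\zeta)XY+Y^2/\eps.
\]
This is nonnegative, since $(1+2\zeta)^2\le6(1+\zeta+\zeta^2)$.

The process $G$ is nonnegative and vanishes at the end of the window. Hence (\ref{loc1}) holds with
\[
H=\partial_3G\ge\phi_1^4\phi_2^4\phi'_3,\qquad H'=(\partial_1+\partial_2)G\le8\big(\eps+\phi_3+\phi_3^2/\eps\big).
\]
By (\ref{loc2}) and (\ref{step2}),
\[
\kappa\limsup_{r\downarrow0}\int\ov{\phi_1^4\phi_2^4\phi_3'}\,d\pi\le8\eps|\pi|.
\]
The left-hand side does not depend on $\eps$, so it is zero. The sum $\phi_3+\phi_3'$ is bounded below by a positive constant. Using (\ref{step2}) once more, we find that $\int\ov{\phi_1^4\phi_2^4}\,d\pi\to0$. Thus, for each $\beta>0$,
\[
\int\ov{1_{\{m^1\wedge m^2\ge\beta\}}}\,d\pi\longrightarrow0.
\]
Together with Lemma~\ref{L:mass}, this shows that $\pi$ gives no mass to any bounded time interval. This contradicts $|\pi|>0$.
\end{proof}

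\subsection{Two-point motions}

\begin{prop}[Uniqueness for two strings]\label{P:two}
Any two contact flows $\Pb$ and $\Pb'$ have the same two-point motion.
\end{prop}

\begin{proof}
Fix $(f^1,f^2)\in\Xc^2$ and a step size $\delta>0$. Consider the Markov chain started in $(f^1,f^2)$ that in each step applies the time $\delta$ two-point kernel of either $\Pb$ or $\Pb'$, with equal probabilities. We show that its law after $\lfloor t/\delta\rfloor$ steps tends, as $\delta\downarrow0$, to the time $t$ law under $\Pb_{(f^1,f^2)}$. As the chain is symmetric in $\Pb$ and $\Pb'$, this proves the proposition.

\medskip\noindent\emph{Step 1: a coupling.} We define a chain $(h,g,\ti g)$ started in $(f^1,f^2,f^2)$. In one step, run the seven strings started in
\[
h,\quad g,\quad\ti g,\quad h\wedge\ti g,\quad h\vee\ti g,\quad g\wedge\ti g,\quad g\vee\ti g
\]
under $\Pb$ for time $\delta$, and write $\Phi(\cdot)$ for their final states. By Proposition~\ref{P:ord}, the triple $(\Phi(h\wedge\ti g),\Phi h,\Phi(h\vee\ti g))$ has the same law as it would have under $\Pb'$. Using a regular conditional distribution, sample $g'$ so that this triple together with $g'$ has the law of the final states of $(h\wedge\ti g,h,h\vee\ti g,\ti g)$ under $\Pb'$. The new state is $(\Phi h,\Phi g,\ti g_{\rm new})$, where $\ti g_{\rm new}$ is $\Phi\ti g$ or $g'$ according to a fair coin.

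The pair $(h,g)$ evolves according to $\Pb$, and $(h,\ti g)$ is the chain described above. Put
\[
w:=\ti g-h,\qquad v:=\ti g-g,\qquad(y^1,y^2,y^3,y^4):=(w^+,w^-,v^+,v^-).
\]
We must show that $v$ vanishes in the limit.

\medskip\noindent\emph{Step 2: estimates for one step.} Here $\E_0$ denotes expectation given the past up to the start of the step, and relations hold pointwise on $\T$. The gaps
\[
a^1:=\Phi(h\vee\ti g)-\Phi h,\quad a^2:=\Phi h-\Phi(h\wedge\ti g),\quad
a^3:=\Phi(g\vee\ti g)-\Phi g,\quad a^4:=\Phi g-\Phi(g\wedge\ti g)
\]
are nonnegative. They start from $y^1,\dots,y^4$, so $\E_0a^b=S_\delta y^b$. Both flows preserve order, so $-a^2\le w_{\rm new}\le a^1$. Since also $\E_0w_{\rm new}=S_\delta w$,
\[
\lambda:=S_\delta y^1-\E_0y^1_{\rm new}=S_\delta y^2-\E_0y^2_{\rm new}\ge0.
\]
We can write $\lambda=(\lambda_1+\lambda_2)/2$, where $\lambda_1$ and $\lambda_2$ are the corresponding quantities for the two outcomes of the coin.

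For either outcome,
\[
|w_{\rm new}-(a^1-a^2)|\le(a^1-y^1_{\rm new})+(a^2-y^2_{\rm new}).
\]
So $\Phi\ti g$ and $g'$ are within mean distance $2\lambda_1$ and $2\lambda_2$, respectively, of the same function $\Phi h+a^1-a^2$. The error $e:=\ti g_{\rm new}-\Phi\ti g$ therefore satisfies $\E_0|e|\le2\lambda$. It has mean zero, so $\E_0e^\pm\le\lambda$.

Since $-a^4\le\Phi\ti g-\Phi g\le a^3$, we have $y^3_{\rm new}\le a^3+e^+$ and $y^4_{\rm new}\le a^4+e^-$. Consequently,
\[
\nu:=\E_0y^3_{\rm new}-S_\delta y^3=\E_0y^4_{\rm new}-S_\delta y^4\le\lambda.
\]

Let $J^b:=y^b_{\rm new}-a^b$, and let an index $j$ refer to the $j$th step. By telescoping, $\sum_j\E\|\lambda_j\|_1\le\|w_0\|_1$. This bounds the total expected masses of $J^1,J^2\le0$ and of the positive parts of $J^3,J^4$. Since $y^3,y^4$ are nonnegative and start in zero, the negative parts of $J^3,J^4$ have no more total expected mass than the positive parts. Thus
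\begin{equation}\label{J}
\sum_j\E\|J^b_j\|_1\le2\|w_0\|_1\qquad(b=1,\dots,4).
\end{equation}

\medskip\noindent\emph{Step 3: passage to the limit.} Define $y^{b,\delta}$ in continuous time by following the $b$th gap during each step and jumping by $J^b$ at its end. Between jumps it solves the heat equation with a noise $N^{b,\delta}$. By (\ref{ind}), the covariance of two gaps with endpoints $l\le u$ and $l'\le u'$ is
\[
1_{\{u=u'\}}+1_{\{l=l'\}}-1_{\{u=l'\}}-1_{\{l=u'\}}.
\]
This is zero if one gap is closed, and at least $-1$ if both are open. Hence
\begin{equation}\label{pre}
\gamma^\delta_{bb}=2\cdot1_{\{y^{b,\delta}>0\}},\qquad\gamma^\delta_{bc}\ge-\tfrac12\gamma^\delta_{bb}.
\end{equation}

At the times $j\delta$, each of $h,g,\ti g$ has the law of a Gaussian string sampled at those times. So these processes are tight, with continuous limits. During a step, each of the seven strings is the heat flow of its initial state plus a Gaussian field, whose supremum has $p$th moment $O(\delta^{p/5})$ for every $p$. The same description applies to $g'$. It follows that on bounded time intervals the maximal displacement within a step tends to zero in $L^2$, and so does $\max_j\|J^b_j\|_\infty$. By Doob's inequality, the same holds for the maximum of the conditional means of the $J^b_j$.

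Now consider the martingale $\sum_j(J^b_j-\E_0J^b_j,\psi)$. Its quadratic variation is at most its largest increment times its total variation. By (\ref{J}) and Davis's inequality, it tends to zero locally uniformly in probability. We may therefore replace the jumps by $-\Lambda^\delta$ for $b=1,2$ and by $A^\delta$ for $b=3,4$, where $\Lambda^\delta$ and $A^\delta$ place the measures $\lambda_j\,dx$ and $\nu_j\,dx$ at time $j\delta$.

The nonnegative measures $\Lambda^\delta$ and $\Lambda^\delta-A^\delta$ have bounded expected mass, so they are vaguely tight. By Lemma~\ref{L:lim}, any sequence $\delta\downarrow0$ has a subsequence along which all these objects converge jointly in law. The limit satisfies $(y^1,y^2,y^3,y^4)=(w^+,w^-,v^+,v^-)$, and satisfies (\ref{four}) in the sense of distributions. Since $y$ and $N$ are continuous, $\Lambda$ and $A$ have no atoms in time, and (\ref{four}) holds at all times.

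\medskip\noindent\emph{Step 4: conclusion.} Conditions (H1) and (H2) follow from (\ref{pre}) and the locally uniform convergence of $y^{b,\delta}$. For (H3), note that $w=y^1-y^2$ solves the heat equation with noise $N^1-N^2$ and no source. By Lemma~\ref{L:zero}, $\gamma_{11}=\gamma_{22}=\gamma_{12}$ on $\{w=0\}$.

Next, take a rational time $s$ and a test function $\psi$. From time $s$ until $w$ first fails to be positive on the support of $\psi$, we have $y^2=0$ on that support. During this period, (\ref{four}) shows that the martingale $N^2(\psi)$ has finite variation, so it is constant. Countably many choices of $s$ and $\psi$ give $\gamma_{22}=0$ on $\{w>0\}$. In the same way, $\gamma_{11}=0$ on $\{w<0\}$. This proves (H3) for the pair $(1,2)$, and the argument for $(3,4)$ is identical.

Proposition~\ref{P:nocreate} now gives $A\le0$. Testing (\ref{four}) with $\psi=1$ yields
\[
\E\|v_t\|_1=2\,\E A([0,t]\times\T)\le0.
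\]
Thus $\ti g=g$ in every subsequential limit.
\end{proof}

\section{Proofs of the main results}\label{S:main}

\subsection{Characterisation}\label{S:char}

We first observe that for $\rho_n$ as in Theorem~\ref{T:she}, the $\rho_n$-systems satisfy the assumptions of Proposition~\ref{P:lim}. They preserve order by Lemma~\ref{L:comp}(b). They are tight because the law of each single string depends only on its initial state. By Lemma~\ref{L:lim}, their limit points are systems of strings. These satisfy (\ref{contact}), because $\rho_n(g^i-g^j)$ tends to zero uniformly on compact sets where the limiting strings differ.

\begin{proof}[Proof of Theorems~\ref{T:ord} and \ref{T:main}]
By this observation, the $\rho^\eps$-systems converge to a contact flow $\Pb^*$ along some sequence $\eps\downarrow0$. This proves existence in both theorems, and Proposition~\ref{P:ord} completes the proof of Theorem~\ref{T:ord}.

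Let $\Pb$ be any contact flow, and fix $f\in\Xc^k$ and $t>0$. For $F\in\Ti$, let $\mathcal D(F)$ be the expectation of $F(h_t)$ under $\Pb^*_f$ minus that under $\Pb_f$. Since single strings are Gaussian, we can pass to the limit in (\ref{upper}) and obtain $\mathcal D\ge0$ on $\Ti_+$. The function
\[
Q(f):=\sum_{i<j}(f^i,1)(f^j,1)
\]
has $Q_{ij}=1$ for $i\ne j$, and $\mathcal D(Q)=0$ by Proposition~\ref{P:two}. For any $F\in\Ti$, both $LQ+F$ and $LQ-F$ belong to $\Ti_+$ when $L$ is large. Hence $\mathcal D(F)=0$. So $\Pb$ and $\Pb^*$ have the same transition kernels and are equal.
\end{proof}

\subsection{Invariance principles}

\begin{proof}[Proof of Theorems~\ref{T:ising} and \ref{T:she}]
It suffices to check the assumptions of Proposition~\ref{P:lim}. Indeed, by Theorem~\ref{T:main}, (\ref{contconv}) then holds along the full sequence. Applying it at the successive starting times, with the Markov property, gives joint convergence of the paths. As the limits are continuous, the convergence is locally uniform, which implies convergence in $\Pi(\Xc)$. The assumptions have already been checked for Theorem~\ref{T:she}, so we turn to the lattice model.

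The set $\Xc_n$ is closed under $\wedge$ and $\vee$. Suppose that $\eta\le\eta'$ and that an update raises $\eta(x)$ from $y-1$ to $y+1$. If $\eta'(x)=y-1$, then $\eta'(x\pm1)=y$, so $\eta'(x)$ is raised too. Downward moves are symmetric, and hence order is preserved.

Each corner flips at rate $\frac12$, so with $\Delta$ the discrete Laplacian,
\[
d\eta_t(x)=\tfrac12\Delta\eta_t(x)\,dt+dM_t(x).
\]
The martingales $M(x)$ at different sites are orthogonal, and the mean height is conserved. For two interfaces, the predictable bracket at $x$ has rate $c^n_{ij}=2$ if they have the same corner at the same height, and rate zero otherwise.

Write $\eta_t=q_t\eta_0+\zeta_t$, where $q_t$ is now the semigroup of $\frac12\Delta$ on $\Z/n\Z$. After rescaling, the first term converges locally uniformly to the heat flow of the limiting initial state. By Fourier expansion, for $s,t\le Tn^2$ the stochastic integral $\zeta_t(x)-\zeta_s(y)$ has bracket at most $C_T(|x-y|+|t-s|^{1/2})$. Its jumps are bounded. For integer times, the Burkholder--Rosenthal inequality therefore gives
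\[
\|\zeta_t(x)-\zeta_s(y)\|_{L^p}\le C_{p,T}\big(|x-y|^{1/2}+|t-s|^{1/4}\big).
\]
With probability tending to one, no height changes by more than $C\log n$ between two consecutive integer times up to $Tn^2$. Kolmogorov's criterion now gives tightness, with continuous limits.

Lemma~\ref{L:lim} applies to the martingales $n^{-3/2}\sum_x\psi(x/n)M^i_{n^2t}(x)$. So each limit point solves the heat equation with a noise whose covariance $c$ is a weak limit of $c^n$. Since $c^n_{ij}$ vanishes where the heights differ, (\ref{contact}) holds.

It remains to show that $c_{ii}=1$. The slopes $s(x):=\eta(x)-\eta(x-1)$ form a symmetric simple exclusion process, and $c^n_{ii}(x)=1-s(x)s(x+1)$. We use the replacement lemma \cite[Theorem~2.1]{KOV89}, which holds for arbitrary initial states. It says that in diffusively scaled space-time averages, $s(x)s(x+1)$ may be replaced by the square of the mean slope over $[x-\eps n,x+\eps n]$. The error tends to zero in probability as first $n\to\infty$ and then $\eps\downarrow0$. By tightness of the rescaled heights, that mean slope is $O(\eps^{-1}n^{-1/2})$ in probability, uniformly on bounded time intervals. Hence $c_{ii}=1$.
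\end{proof}

\subsection{Coalescence}

\begin{proof}[Proof of Theorem~\ref{T:coal}]
By passing to $f\wedge g$ and $f\vee g$, it suffices to prove (\ref{coal}) for ordered strings. Let $w\ge0$ be their difference. Its mass $M_t:=(w_t,1)$ is a nonnegative martingale with $d[M]=2a_t\,dt$, where $a_t$ is the Lebesgue measure of $\{w_t>0\}$. By (\ref{mild}), for each stopping time $\sigma$,
\begin{equation}\label{L2}
\E\big[\|w_t\|_2^2\,1_{\{t\le\sigma\}}\big]\le\|S_tw_0\|_2^2+\E\int_0^{t\wedge\sigma}p_{2(t-s)}(0)\,d[M]_s,
\end{equation}
with equality if $\sigma=\infty$.

Assume that $M_0\in(m/2,2m)$, and let $\sigma$ be the exit time from this interval. Then $M_0^2+\E[M]_\sigma\le4m^2$. Since $\|S_tw_0\|^2_2\le M_0^2p_{2t}(0)$, integrating (\ref{L2}) gives $\E\int_0^{T\wedge\sigma}\|w_t\|_2^2\,dt\le4m^2V(T)$. Using $M_t\le\sqrt{a_t}\,\|w_t\|_2$ and Cauchy--Schwarz, we obtain
\[
\tfrac m2\,\E[T\wedge\sigma]\le(2m^2)^{1/2}\big(4m^2V(T)\big)^{1/2}.
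\]
As $T/\sqrt{V(T)}$ is comparable to $\ell(T)$, this shows that $\P[\sigma>T]\le Cm/\ell(T)$. The right-hand side is at most $\frac12$ when $T$ is a large multiple of $\vartheta(m):=m^{4/3}+m^2$. By the Markov property, $\E\sigma\le C\vartheta(m)$.

Observe $M$ on the levels $2^jM_0$, $j\in\Z$. It performs a random walk that steps up with probability $\frac13$, so the expected number of visits to level $j$ is at most $3(1\wedge2^{-j})$. Let $L:=\ell(t)$ and assume that $M_0<L$, as otherwise there is nothing to prove. The expected time before $M$ hits $0$ or $L$ is at most
\[
C\sum_{j:\,2^jM_0<L}(1\wedge2^{-j})\,\vartheta(2^jM_0)\le C'M_0\,\vartheta(L)/L\le2C'M_0t/L.
\]
The probability that $M$ ever hits $L$ is at most $M_0/L$. Markov's inequality now gives $\P[M_t>0]\le CM_0/L$, which is (\ref{coal}).

Let $w^\delta$ be the gap between the strings started in $f$ and $f+\delta$. By uniqueness, the law of the web is invariant under vertical shifts. Therefore
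\[
\E[K_t]-1=\lim_{j\to\infty}\delta_j^{-1}\P[w^{\delta_j}_t\ne0],\qquad\delta_j:=2^{-j},
\]
and the upper bound follows from (\ref{coal}).

For the lower bound, let $\delta$ be small and let $b\in[\sqrt{V(t)},2\sqrt{V(t)}]$ be a multiple of $\delta$. The gap $w^b$ is a sum of $b/\delta$ nonnegative gaps, each distributed as $w^\delta$. Let $M$ be the mass of $w^\delta$. Using (\ref{L2}) twice,
\[
p_{2t}(0)\,\E[M]_t\le\E\|w^\delta_t\|_2^2\le\frac\delta b\,\E\|w^b_t\|_2^2\le\frac\delta b\big(b^2+2V(t)\big)\le4\delta\sqrt{V(t)}.
\]
Since $p_{2t}(0)$ is comparable to $V(t)/t$, this gives $\E[M]_t\le C\delta\ell(t)$. By Cauchy--Schwarz,
\[
\P[M_t>0]\ge\frac{\delta^2}{\delta^2+C\delta\ell(t)}.
\]
Divide by $\delta$ and let $\delta\downarrow0$.
\end{proof}

\end{document}
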